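\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{The discrepancy of balls, curvature, and Tverberg's theorem with tolerance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $d\ge 2$, the largest discrepancy of $n$ points in $\R^d$ with respect to balls is $\Theta_d(n^{1/2-1/(2d)}\sqrt{\log n})$. The logarithm in the 1993 bound of Matou\v{s}ek, Welzl, and Wernisch is therefore necessary, already for discs in the plane. We also show that Beck's upper bound for spherical cap discrepancy is attained by measures whose density is arbitrarily close to $1$.

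More generally, we find the order of the halfspace discrepancy of points on any semialgebraic set of dimension $k\ge 2$. The logarithm appears exactly when the set is curved. On a curved set, a Tverberg partition into $r$ parts with tolerance $t$ requires $rt+\Theta(t^{1/2-1/(2k)}\sqrt{\log t})$ points.
\end{abstract}

\maketitle

\section{Introduction}

Tverberg's theorem says that any $(r-1)(d+1)+1$ points of $\R^d$ have a partition into $r$ parts whose convex hulls share a point \cite{Tve66}. Such a partition has \emph{tolerance} $t$ if the hulls still share a point after any $t$ of the points are deleted. The notion goes back to Larman \cite{Lar72}. For fixed $d$ and $r$, Garc\'ia-Col\'in, Raggi, and Rold\'an-Pensado showed that $rt+o(t)$ points guarantee tolerance $t$ \cite{GRR17}, and Sober\'on reduced the error term to $\tilde O(\sqrt t)$ \cite{Sob18}.

Lopez and Sober\'on recently tied this error term to discrepancy \cite{LS26}. For $d\ge2$ they proved that its order is $t^{1/2-1/(2d)}$. They also treated hyperplanes of $\R^d$, by lifting them to a $d$-dimensional set in a larger space. There their bound has an additional factor $\sqrt{\log t}$, which comes from the dual shatter function theorem of Matou\v{s}ek, Welzl, and Wernisch \cite{MWW93}.

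Whether that theorem loses a logarithm in geometric situations is an old question; see \cite{Mat10} for background. The basic case is that of balls. Any $n$ points of $\R^d$ can be colored red and blue so that in each ball the two colors differ by $O(n^{1/2-1/(2d)}\sqrt{\log n})$ \cite{MWW93}. The classical lower bound is $\Omega(n^{1/2-1/(2d)})$, and it holds even for halfspaces \cite{Ale90,CMS95}. For halfspaces, Matou\v{s}ek removed the logarithm from the upper bound \cite{Mat95}. The logarithm is needed for certain abstract set systems \cite{Mat97,ARS99}, but as far as we know it has not been shown to be needed for balls or any other family of semialgebraic ranges of bounded complexity. Our first result closes the gap for balls.

\begin{theorem}\label{thm:balls}
Let $d\ge2$. The largest discrepancy of $n$ points in $\R^d$ with respect to balls is
\[
\Theta_d\left(n^{1/2-1/(2d)}\sqrt{\log n}\right).
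\]
The same holds for $n$ points on the sphere $S^d$ with respect to spherical caps.
\end{theorem}

Balls are the traces of halfspaces on a paraboloid, and only the curvature of the paraboloid matters. For $V\subset\R^D$, let $\disc(V,n)$ be the largest discrepancy of $n$ points of $V$ with respect to halfspaces. Let $N_V(t,r)$ be the least $N$ such that any $N$ points of $V$ have a partition into $r$ parts with tolerance $t$.

\begin{definition}
A semialgebraic set of dimension $k$ is \emph{flat} if, outside a semialgebraic set of smaller dimension, it is covered by finitely many $k$-dimensional affine subspaces. Otherwise it is \emph{curved}.
\end{definition}

\begin{theorem}\label{thm:main}
Let $V\subset\R^D$ be a semialgebraic set of dimension $k\ge2$ and let $r\ge2$. Put $\alpha=1/2-1/(2k)$. As $n,t\to\infty$,
\begin{align*}
\disc(V,n)&=\Theta_V(n^{\alpha}), & N_V(t,r)&=rt+\Theta_{V,r}(t^{\alpha}) &&\text{if $V$ is flat,}\\
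\disc(V,n)&=\Theta_V(n^{\alpha}\sqrt{\log n}), & N_V(t,r)&=rt+\Theta_{V,r}(t^{\alpha}\sqrt{\log t}) &&\text{if $V$ is curved.}
\end{align*}
\end{theorem}

The flat case follows from earlier work. The new part is the lower bound in the curved case. For example, the error term for tolerance has order $t^{1/4}$ on a plane and $t^{1/4}\sqrt{\log t}$ on a two-dimensional sphere or circular cylinder.

The same gap occurs when a measure is approximated by points. Beck proved that the least possible cap discrepancy of $n$ points on $S^d$, relative to the uniform measure, lies between constant multiples of $n^{-1/2-1/(2d)}$ and $n^{-1/2-1/(2d)}\sqrt{\log n}$ \cite{Bec84a,Bec84b}. The upper bound holds for every measure with a density, by \cite{MWW93} and the sampling argument recalled in Section~\ref{sec:lower}. We show that it is attained arbitrarily near the uniform measure.

\begin{theorem}\label{thm:caps}
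Let $d\ge2$ and $0<\eps<1$. There is $c=c(d,\eps)>0$ such that, for every sufficiently large $n$, some probability measure $\mu$ on $S^d$ has the following properties. Its density with respect to the uniform probability measure lies in $[1-\eps,1+\eps]$, and every nonempty multiset $P$ of at most $n$ points of $S^d$ satisfies
\[
\sup_{H\text{ a cap}}\left|\frac{|P\cap H|}{|P|}-\mu(H)\right|\ \ge\ c\,n^{-1/2-1/(2d)}\sqrt{\log n}.
\]
\end{theorem}

\begin{remark}
The measure in Theorem~\ref{thm:caps} depends on $n$. We do not settle Beck's problem for the uniform measure itself.
\end{remark}

\begin{remark}
The lift in \cite{LS26} sends the hyperplane $\{x:a^\top x=b\}$, with $\|a\|=1$, to $(aa^\top,ba)$. All the matrices $aa^\top$ have the same Euclidean norm, so $aa^\top$ is constant on any segment contained in the image. For $d\ge2$ the image is therefore curved. By Theorem~\ref{thm:main}, the discrepancy bound in \cite[Corollary 4]{LS26} is sharp, and so is the resulting tolerance bound for the convex hulls of the lifted hyperplanes. We claim no lower bound for regression hulls, which may intersect when the lifted hulls do not.
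\end{remark}

The proof is a counting argument. On a curved set, thin slabs give polynomially many more almost orthogonal test functions than there are degrees of freedom. We use them to show that the measures near a given one cannot be sorted into few classes that look alike to all halfspaces. Sets of $n$ points can be sorted in this way, so some measure is far from every point set.

Several ingredients are borrowed. Volume lower bounds for discrepancy appear in \cite{LSV86,Ban93,DNTT18}. The random sums in Section~\ref{sec:volume} are modeled on sparse superposition codes \cite{JB12}. The compression of point sets in Section~\ref{sec:measures} combines Maurey's empirical method \cite{Pis81} with the randomized telescoping of Rhee and Glynn \cite{RG15}.

\section{Notation and results from discrepancy theory}

Logarithms are natural and halfspaces are closed. Throughout, $k\ge2$ and
\[
\alpha=\frac12-\frac1{2k},\qquad G(n)=n^{\alpha}\sqrt{\log n}.
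\]

\subsection{Two colors}

The discrepancy of a family $\mathcal R$ of subsets of a finite set $X$ is
\[
\min_{\chi:X\to\{-1,1\}}\ \max_{R\in\mathcal R}\Big|\sum_{x\in R}\chi(x)\Big|.
\]
Its hereditary discrepancy is the largest discrepancy of a restriction of $\mathcal R$ to a subset of $X$.

\begin{theorem}[Matou\v{s}ek, Welzl, Wernisch \cite{MWW93}]\label{thm:mww}
Let $s>1$ and $|X|=n\ge2$. Suppose that, for all $m\ge1$, any $m$ members of $\mathcal R$ divide $X$ into at most $Am^s$ classes according to membership. Then $\mathcal R$ has discrepancy $O_{A,s}(n^{1/2-1/(2s)}\sqrt{\log n})$.
\end{theorem}

\begin{theorem}[Alexander \cite{Ale90}, Matou\v{s}ek \cite{Mat95}; see also \cite{CMS95}]\label{thm:flat}
We have $\disc(\R^k,n)=\Theta_k(n^\alpha)$.
\end{theorem}

We use two facts about a semialgebraic set $V$ of dimension $j$. It is a finite union of connected smooth semialgebraic manifolds \cite[Section 2.9]{BCR98}. Also, any $m$ halfspaces divide it into $O_V(m^j)$ classes according to membership. This follows by applying the theorem of Basu, Pollack, and Roy \cite{BPR96} to the Zariski closure of $V$.

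\subsection{More colors and tolerance}

The discrepancy of a partition $X=X_1\sqcup\dots\sqcup X_r$ of a finite set in $\R^D$ is
\[
\max_{H,\,j}\left|\,|X_j\cap H|-\frac{|X\cap H|}{r}\right|,
\]
where $H$ ranges over halfspaces. Let $\Delta_r(V,n)$ be the least number such that every set of $n$ points in $V$ has a partition into $r$ parts with at most this discrepancy. In particular, $\disc(V,n)=2\Delta_2(V,n)$.

\begin{theorem}[Doerr, Fouz \cite{DF10}]\label{thm:df}
Every finite $X\subset\R^D$ has a partition into $r$ parts whose discrepancy is at most three times the hereditary discrepancy of halfspaces on $X$.
\end{theorem}

\begin{lemma}[Lopez, Sober\'on {\cite[Lemmas 1 and 4]{LS26}}]\label{lem:ls}
Let $t,p$ be positive integers, and consider a partition of $X\subset\R^D$ into $r$ parts with discrepancy $\Delta$.
\begin{enumerate}
\item If $|X|>rt+r^2\Delta$, the partition has tolerance $t$.
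\item If $|X|=rt+p$ and $\Delta\ge p$, the partition does not have tolerance $t$.
\end{enumerate}
\end{lemma}

For a probability measure $\mu$ and a nonempty finite multiset $P$ in $\R^D$, we write
\[
e(P,\mu)=\sup_H\left|\frac{|P\cap H|}{|P|}-\mu(H)\right|,
\]
again with the supremum over halfspaces.

\section{Upper bounds and flat sets}

\begin{lemma}\label{lem:upper}
The upper bounds in Theorem~\ref{thm:main} hold, as do the lower bounds for flat sets. Moreover, $\Delta_r(V,n)=O_V(G(n))$ for $n\ge2$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:mww} with $s=k$ gives $\disc(V,n)=O(G(n))$. If $V$ is flat, we color the points in each of the affine subspaces separately using Theorem~\ref{thm:flat}. We color the remaining points using Theorem~\ref{thm:mww} with $s=k-1/2$. This gives $\disc(V,n)=O(n^\alpha)$.

Both bounds apply to subsets, so Theorem~\ref{thm:df} gives the same bounds for $\Delta_r(V,n)$. For $n\le 2rt$ these are $O(G(t))$ and $O(t^\alpha)$, respectively. Lemma~\ref{lem:ls}(1) now gives the upper bounds on $N_V(t,r)$.

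A flat set contains a relatively open subset of a $k$-dimensional affine subspace. It thus contains an affine copy of every finite subset of $\R^k$. The lower bounds follow from Theorem~\ref{thm:flat} and from the bound $N_{\R^k}(t,r)\ge rt+\Omega_{k,r}(t^\alpha)$ of \cite[Theorem 1]{LS26}.
\end{proof}

\section{A volume estimate}\label{sec:volume}

The logarithm comes from the next lemma. Its first hypothesis is satisfied by an orthonormal basis. Its second hypothesis says that there are far more than $N$ essentially different vectors.

\begin{lemma}\label{lem:volume}
For $K\ge1$ and $0<\gamma<1$ there is $c_0\in(0,1)$ such that the following holds for all sufficiently large $N$. Let $(\Omega,\nu)$ be a probability space and let $(v_\omega)_{\omega\in\Omega}$ be a measurable family of unit vectors in $\R^N$. Suppose that, for every $\omega\in\Omega$ and a $\nu$-random $\omega'$,
\begin{equation}\label{eq:hyp}
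\E\ip{v_\omega}{v_{\omega'}}^2\le \frac KN,
\qquad
\Pr\big[\,|\ip{v_\omega}{v_{\omega'}}|>N^{-\gamma}\big]\le N^{-1-\gamma}.
\end{equation}
Put $\|z\|_*=\sup_\omega|\ip{v_\omega}{z}|$. Then every closed set $S\subset[0,1]^N$ of $\|\cdot\|_*$-diameter at most $c_0\sqrt{\log N}$ has volume at most $e^{-c_0N}$.
\end{lemma}

\begin{proof}
Let $m=\lfloor N/(64K\log N)\rfloor$. Choose $\omega_1,\dots,\omega_m$ according to $\nu$ and uniform signs $\sigma_1,\dots,\sigma_m$, all independently. Set $z=\sum_i\sigma_iv_{\omega_i}$.

Fix $\omega$. Except with probability $mN^{-1-\gamma}$, all the terms $\sigma_i\ip{v_\omega}{v_{\omega_i}}$ have absolute value at most $N^{-\gamma}$. Replace any larger term by $0$. The resulting terms are independent and symmetric, with total variance at most $1/(64\log N)$. By Bernstein's inequality, for large $N$,
\begin{equation}\label{eq:tail}
\Pr\big[\,|\ip{v_\omega}{z}|>\tfrac14\big]
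\le mN^{-1-\gamma}+2\exp\left(-\frac{1/16}{\frac1{32\log N}+\frac16N^{-\gamma}}\right)
\le N^{-\gamma}.
\end{equation}
The same estimate holds if one term of $z$ is omitted.

For $y\in\R^N$, let $B(y)=\{\omega:|\ip{v_\omega}{y}|>1/4\}$. Call $y$ \emph{thin} if $\|y\|_2^2\le4m$ and $\nu(B(y))\le8N^{-\gamma}$. We have $\E\|z\|_2^2=m$, and \eqref{eq:tail} gives $\E\,\nu(B(z))\le N^{-\gamma}$. By Markov's inequality, $z$ is thin with probability at least $5/8$.

Next, condition on $\omega_i$ and apply \eqref{eq:tail} to the other $m-1$ terms. This shows that $|\ip{v_{\omega_i}}{z}|\ge3/4$ with probability at least $1-N^{-\gamma}$. Hence, with probability at least $1/2$, the vector $z$ is thin and $|\ip{v_{\omega_i}}{z}|\ge3/4$ for at least $m/2$ indices $i$. Call this event $\mathcal E$.

Let $\mathcal Z$ be a maximal set of thin vectors with pairwise $\|\cdot\|_*$-distances at least $1/2$. It is finite, since $\|\cdot\|_*\le\|\cdot\|_2$. If $\mathcal E$ occurs, some $y\in\mathcal Z$ satisfies $\|z-y\|_*<1/2$. Then at least $m/2$ of the $\omega_i$ belong to $B(y)$. For a fixed thin $y$, this has probability at most $2^m(8N^{-\gamma})^{m/2}$. Therefore, for large $N$,
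\[
|\mathcal Z|\ge\frac12\left(\frac{N^\gamma}{32}\right)^{m/2}\ge e^{\beta N},
\qquad\text{where }\beta=\frac{\gamma}{200K}.
\]

Choose $\delta>0$ with $\delta+\sqrt{\pi\delta}\le\beta/2$. Put $c_0=\min\{\beta/2,\delta/3\}$ and $\lambda=\delta\sqrt{\log N}$. The $\|\cdot\|_*$-diameter of $S$ is less than $\lambda/2$, so the translates $S+\lambda y$, for $y\in\mathcal Z$, are pairwise disjoint. Since $\|\lambda y\|_2^2\le\delta^2N$, they lie within Euclidean distance $\delta\sqrt N$ of the cube. The volume of this neighborhood is at most
\[
e^{\delta N}\int_{\R^N}e^{-\dist(x,[0,1]^N)^2/\delta}\,dx
=e^{\delta N}\big(1+\sqrt{\pi\delta}\big)^N\le e^{\beta N/2}.
\]
Thus $\vol S\le e^{-\beta N/2}\le e^{-c_0N}$.
\end{proof}

\section{Slabs on a curved set}\label{sec:slabs}

We now construct vectors satisfying \eqref{eq:hyp}. Let $V\subset\R^D$ be curved of dimension $k$, and let $I=[-1,1]^k$.

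\begin{lemma}\label{lem:patch}
After an affine change of coordinates, there is a smooth map $\Gamma:I\to V$ of the form $\Gamma(u)=(u,h(u),\dots)$, where $h$ is real-valued and $\partial_1^2h\ge1$ on $I$.
\end{lemma}

\begin{proof}
The set $V$ contains a connected smooth $k$-manifold that lies in no $k$-dimensional affine subspace. Locally, this manifold is the graph of a map $\R^k\to\R^{D-k}$. These maps cannot all be affine, so some component $h$ of one of them has nonzero Hessian at some point. Move that point to $u=0$, and change the coordinates $u$ linearly so that $\partial_1^2h(0)\ne0$. Finally, rescale $u$ and multiply $h$ by a suitable constant.
\end{proof}

Fix such a map. In this section, $C$ denotes positive constants that depend only on $\Gamma$ and on the fixed choices below. Write $u=(x,y)$ with $x\in[-1,1]^{k-1}$ and $y\in[-1,1]$. Since $k\ge2$, the first coordinate $u_1=x_1$ is different from $y$.

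For a small $\tau>0$, let $\Omega=[-\tau,\tau]^{k+1}$, with the uniform probability measure $\nu$. Write $\omega=(a,b,c)$, where $a,c\in\R$ and $b\in\R^{k-1}$. Define an affine function on $\R^D$ by
\[
\ell_\omega(p)=p_k-ap_{k+1}-\sum_{i<k}b_ip_i-c.
\]
Its restriction to the patch is
\[
L_\omega(x,y)=\ell_\omega(\Gamma(x,y))=y-ah(x,y)-b\cdot x-c.
\]
We take $\tau$ so small that, on $I$,
\begin{equation}\label{eq:mono}
\tfrac12\le\partial_yL_\omega\le2,\qquad |L_\omega-y|\le\tfrac14.
\end{equation}
In particular,
\begin{equation}\label{eq:slab}
\vol\{u\in I:|L_\omega(u)|\le s\}\le Cs\qquad\text{for all }s>0.
\end{equation}
The next lemma is where curvature is used.

\begin{lemma}\label{lem:overlap}
If $\tau$ is sufficiently small, then for all $\omega,\omega'\in\Omega$ with $a\ne a'$ and all $0<s\le1/2$,
\[
\vol\{u\in I:|L_\omega(u)|\le s,\ |L_{\omega'}(u)|\le s\}\le Cs^{3/2}|a-a'|^{-1/2}.
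\]
\end{lemma}

\begin{proof}
Let $|\zeta|\le s$. By \eqref{eq:mono}, the level set $L_\omega=\zeta$ is the graph of a smooth function $Y$ on $[-1,1]^{k-1}$. Put $T(x)=h(x,Y(x))$, so that $Y=\zeta+aT+b\cdot x+c$. With subscripts denoting derivatives, we obtain
\[
Y_1=\frac{ah_1+b_1}{1-ah_y}=O(\tau),\qquad
(1-ah_y)T_{11}=h_{11}+2h_{1y}Y_1+h_{yy}Y_1^2.
\]
Thus $T_{11}\ge1/2$ if $\tau$ is small.

On this level set, $L_{\omega'}$ equals $(a-a')T(x)$ plus an affine function of $x$. Its second derivative in $x_1$ has absolute value at least $|a-a'|/2$. If $|F''|\ge\lambda$ on an interval, then $\{|F|\le s\}$ has length at most $C\sqrt{s/\lambda}$. Indeed, a set of length $l>0$ contains three points at mutual distances at least $l/3$, and we can apply the mean value theorem to their second divided difference. Integrating over the other coordinates of $x$ and over $\zeta\in[-s,s]$, and using \eqref{eq:mono}, proves the lemma.
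\end{proof}

Fix such a $\tau$. Let $\phi$ be the $k$-th derivative of a nonzero smooth real function supported in $[-1,1]$. Its Fourier transform is bounded and vanishes to order at least $k$ at the origin. Hence
\begin{equation}\label{eq:moments}
|\widehat\phi(\xi)|^2\le C|\xi|^{k-1}\qquad\text{for all }\xi\in\R.
\end{equation}
For a large integer $q$, define
\[
f_\omega(p)=\phi(q\ell_\omega(p))\quad(p\in\R^D),\qquad g_\omega=f_\omega\circ\Gamma\in L^2(I).
\]
These functions are bounded by $C$ and are $Cq$-Lipschitz.

For a positive integer $M$, divide $I$ into $N=(Mq)^k$ congruent cubes $Q_1,\dots,Q_N$. Let $\Pi$ be the orthogonal projection of $L^2(I)$ onto the functions that are constant on each cube. We identify this space with $\R^N$ through the orthonormal basis $\mathbf 1_{Q_i}/\sqrt{\vol Q_i}$.

\begin{lemma}\label{lem:frame}
There are constants $M$ and $K$ such that, for all sufficiently large $q$,
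\begin{equation}\label{eq:norm}
C^{-1}q^{-1/2}\le\|\Pi g_\omega\|_2\le Cq^{-1/2},
\end{equation}
and the vectors $v_\omega=\Pi g_\omega/\|\Pi g_\omega\|_2$ satisfy \eqref{eq:hyp} with $\gamma=1/(9k)$.
\end{lemma}

\begin{proof}
Integrating first in $y$ and using \eqref{eq:mono}, we see that $\|g_\omega\|_2$ has order $q^{-1/2}$. Both $g_\omega$ and $\Pi g_\omega$ vanish outside $\{|L_\omega|\le C/q\}$, and $|g_\omega-\Pi g_\omega|\le C/M$. These constants do not depend on $M$. By \eqref{eq:slab}, $\|g_\omega-\Pi g_\omega\|_2\le CM^{-1}q^{-1/2}$. Fixing a sufficiently large $M$ gives \eqref{eq:norm}.

We next use the Plancherel estimate for the Radon transform. Fix $a$ and $\psi\in L^2(I)$, and change variables from $(x,y)$ to $(x,z)$, where $z=y-ah(x,y)$. By \eqref{eq:mono}, there is a compactly supported function $\Psi$ on $\R^k$ with $\|\Psi\|_2\le C\|\psi\|_2$ such that, for all $b$ and $c$,
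\[
\ip{\psi}{g_{(a,b,c)}}=\iint\Psi(x,z)\,\phi\big(q(z-b\cdot x-c)\big)\,dx\,dz.
\]
With the convention $\widehat F(\xi)=\int F(c)e^{-2\pi i\xi c}\,dc$, the Fourier transform of the right side in $c$ is $q^{-1}\widehat\phi(-\xi/q)\,\widehat\Psi(-\xi b,\xi)$. Plancherel's theorem, the substitution $\eta=-\xi b$, and \eqref{eq:moments} give
\begin{align*}
\int_{\R^{k-1}}\int_\R\ip{\psi}{g_{(a,b,c)}}^2\,dc\,db
&=q^{-2}\iint|\widehat\phi(-\xi/q)|^2\,|\xi|^{1-k}\,|\widehat\Psi(\eta,\xi)|^2\,d\eta\,d\xi\\
&\le Cq^{-k-1}\|\psi\|_2^2.
\end{align*}
Take $\psi=v_\omega$. Since $\ip{v_\omega}{\Pi g_{\omega'}}=\ip{v_\omega}{g_{\omega'}}$, it follows from \eqref{eq:norm} that, for every value of $a'$,
\begin{equation}\label{eq:cond}
\E\big[\ip{v_\omega}{v_{\omega'}}^2\ \big|\ a'\big]\le Cq^{-k}\le K/N
\end{equation}
for a suitable constant $K\ge1$. This proves the first part of \eqref{eq:hyp}.

As a function on $I$, the vector $v_\omega$ is bounded by $Cq^{1/2}$ and supported in $\{|L_\omega|\le C/q\}$. Lemma~\ref{lem:overlap} therefore gives
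\[
|\ip{v_\omega}{v_{\omega'}}|\le C\,(q|a-a'|)^{-1/2}.
\]
For large $q$, this can exceed $q^{-1/8}$ only if $|a-a'|<q^{-1/2}$, an event of probability at most $Cq^{-1/2}$. Applying Chebyshev's inequality conditionally on $a'$ and using \eqref{eq:cond}, we obtain
\[
\Pr\big[\,|\ip{v_\omega}{v_{\omega'}}|>q^{-1/8}\big]\le Cq^{-1/2}\cdot\frac{Kq^{1/4}}{N}\le\frac{q^{-1/8}}{N}.
\]
Finally, $q^{-1/8}\le(Mq)^{-1/9}=N^{-\gamma}$ for large $q$. This proves the second part.
\end{proof}

\section{Lower bounds for measures}\label{sec:measures}

We keep the notation of Section~\ref{sec:slabs}. Let $W\supset\Gamma(I)$ be compact and let $\mu_0$ be a probability measure on $W$. Assume that the following hold for some constants $C,\kappa>0$.
\begin{enumerate}
\item[(W1)] For $0<\rho\le1$, the set $W$ meets at most $C\rho^{-k}$ cubes of the grid $\rho\Z^D$.
\item[(W2)] We have $\mu_0\ge\kappa\,\Gamma_*(du)$, where $du$ is Lebesgue measure on $I$.
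\item[(W3)] We have $\mu_0\{|\ell_\omega|\le s\}\le Cs$ for all $\omega\in\Omega$ and $s>0$.
\end{enumerate}
We need two examples. The first is $W=\Gamma(I)$ with $\mu_0=2^{-k}\Gamma_*(du)$, for which (W3) is \eqref{eq:slab}. The second is $V=W=S^k$ with the uniform measure. Here (W3) holds because, for $k\ge2$, a linear coordinate on $S^k$ has bounded density. Theorem~\ref{thm:caps} is the second example of the following result.

\begin{theorem}\label{thm:measure}
For every $0<\eps<1$ there is $c_1>0$ with the following property. For all sufficiently large $n$, there is a probability measure $\mu$ with $(1-\eps)\mu_0\le\mu\le(1+\eps)\mu_0$ such that every nonempty multiset $P$ of at most $n$ points of $W$ satisfies $e(P,\mu)\ge c_1G(n)/n$.
\end{theorem}

\begin{proof}
We will choose a large constant $A\ge1$ and small constants $\theta,c_1\in(0,1)$ at the end. The constants $C,C_1,C_2$ below do not depend on $A,\theta,c_1,\eps$, or $n$, but the meaning of ``large $n$'' may depend on $A,\theta,c_1,\eps$. Choose $q$ so that
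\[
An\le N=(Mq)^k\le2An,
\]
and put $\eta=c_1G(n)/n$. Since $k\ge2$, we have $\eta\le1/q$ for large $n$. Let $c_0$ be the constant of Lemma~\ref{lem:volume} for the vectors of Lemma~\ref{lem:frame}.

\smallskip
\emph{Step 1: A family of measures.}
For $w\in[0,1]^N$, let $\bar w$ be the mean of its coordinates. Put
\[
\psi_w=\sum_{i=1}^N(w_i-\bar w)\mathbf 1_{Q_i},\qquad
\mu_w=\mu_0+\eps\kappa\,\Gamma_*(\psi_w\,du).
\]
By (W2), $\mu_w$ is a probability measure between $(1-\eps)\mu_0$ and $(1+\eps)\mu_0$. Let
\[
U=\{w\in[0,1]^N:|\bar w-1/2|\le N^{-1/2}\}.
\]
Chebyshev's inequality gives $\vol U\ge11/12$. For $w,w'\in U$, we have
\[
\ip{g_\omega}{\psi_w-\psi_{w'}}
=\sqrt{2^k/N}\,\|\Pi g_\omega\|_2\,\ip{v_\omega}{w-w'}-(\bar w-\bar w')\int_Ig_\omega.
\]
The last term has absolute value at most $CN^{-1/2}q^{-1}$, by \eqref{eq:slab}. Thus \eqref{eq:norm} yields
\begin{equation}\label{eq:detect}
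|\ip{v_\omega}{w-w'}|\le\frac{C\sqrt{Nq}}{\eps}\left|\int f_\omega\,d(\mu_w-\mu_{w'})\right|+Cq^{-1/2}.
\end{equation}

Suppose that no $\mu_w$ with $w\in U$ satisfies the conclusion. For each such $w$, choose a multiset $P_w\subset W$ of at most $n$ points with $e(P_w,\mu_w)<\eta$. Repeating all its points equally often, we may assume that $n/2\le|P_w|\le n$. The identity $f_\omega(p)=\int\phi'(s)\mathbf 1[q\ell_\omega(p)\ge s]\,ds$ gives
\begin{equation}\label{eq:quad}
\left|\frac1{|P_w|}\sum_{p\in P_w}f_\omega(p)-\int f_\omega\,d\mu_w\right|\le C\eta.
\end{equation}

\smallskip
\emph{Step 2: Short descriptions of the point sets.}
Let $\Omega'$ be an $n^{-3}$-net of $\Omega$ of size at most $n^C$, and put $\rho=\theta/q$. For $p\in W$ and $j\ge0$, let $p^{(j)}$ be the lower corner of the half-open cube of the grid $2^{-j}\rho\Z^D$ that contains $p$.

Fix $w\in U$. For each $p\in P_w$, counted with multiplicity, choose an independent integer $J_p\ge1$ with $\Pr[J_p=j]=2^{-j}$. Define
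\[
\tilde f_\omega(p)=f_\omega(p^{(0)})+2^{J_p}\left(f_\omega(p^{(J_p)})-f_\omega(p^{(J_p-1)})\right).
\]
The expectation telescopes, so $\E\tilde f_\omega(p)=f_\omega(p)$. Since $f_\omega$ is $Cq$-Lipschitz, we always have $|\tilde f_\omega(p)-f_\omega(p)|\le C\theta$.

Both values are zero unless $p$ lies in the slab $\{|\ell_\omega|\le C/q\}$. By (W3), this slab contains at most $n(C/q+2\eta)\le Cn/q$ points of $P_w$. Hoeffding's inequality and a union bound show that, with probability at least $3/4$, the function
\[
F_w(\omega)=\frac1{|P_w|}\sum_{p\in P_w}\tilde f_\omega(p)
\]
satisfies
\begin{equation}\label{eq:compress}
\left|F_w(\omega)-\frac1{|P_w|}\sum_{p\in P_w}f_\omega(p)\right|\le C\theta\sqrt{\frac{\log n}{nq}}
\qquad\text{for all }\omega\in\Omega'.
\end{equation}
Also, $\sum_pJ_p\le4n$ with probability at least $1/2$, because $\E J_p=2$. Fix an outcome with both properties.

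We count the possible functions $F_w$. By (W1), there are at most $R\le CAn\theta^{-k}$ possible corners $p^{(0)}$, so there are at most $\binom{R+n}{n}$ possible multisets of corners. List the points in the order of their corners. The sequence of integers $J_p$ then has at most $2^{4n}$ possibilities. Given $p^{(0)}$ and $J_p$, there are $2^{DJ_p}$ possibilities for $p^{(J_p)}$, and this point determines $p^{(J_p-1)}$. Altogether, the number of functions $F_w$, as $w$ ranges over $U$, is at most
\begin{equation}\label{eq:count}
\binom{R+n}{n}2^{4n}2^{4Dn}\le(C_2A\theta^{-k})^n.
\end{equation}

\smallskip
\emph{Step 3: Comparing volumes.}
Suppose that $F_w=F_{w'}$. By \eqref{eq:quad} and \eqref{eq:compress},
\[
\left|\int f_\omega\,d(\mu_w-\mu_{w'})\right|\le C\left(\eta+\theta\sqrt{\frac{\log n}{nq}}+\frac q{n^3}\right)
\qquad\text{for all }\omega\in\Omega.
\]
The last term accounts for passing from $\Omega'$ to $\Omega$. We have $N\le2An$ and $q\le(2An)^{1/k}$, so $\eta\sqrt{Nq}\le 2c_1A\sqrt{\log n}$. Substituting in \eqref{eq:detect}, we obtain, for some $C_1\ge1$ and all large $n$,
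\[
\|w-w'\|_*\le\frac{C_1}{\eps}\left(c_1A+\theta\sqrt A\right)\sqrt{\log n}+1.
\]
Set
\[
\theta=\frac{c_0\eps}{3C_1\sqrt A},\qquad c_1=\frac{c_0\eps}{3C_1A}.
\]
Then $\|w-w'\|_*\le c_0\sqrt{\log N}$ for large $n$. With this choice of $\theta$, the number $C_2A\theta^{-k}$ grows only polynomially with $A$. We fix $A$ so large that it is at most $e^{c_0A/2}$.

By \eqref{eq:count}, the functions $F_w$ divide $U$ into at most $e^{c_0N/2}$ classes. By Lemma~\ref{lem:volume}, the closure of each class has volume at most $e^{-c_0N}$. Hence $\vol U\le e^{-c_0N/2}$, which contradicts $\vol U\ge11/12$ for large $n$.
\end{proof}

\section{Lower bounds for discrepancy and tolerance}\label{sec:lower}

We pass from measures to partitions by the standard method of repeatedly keeping one color class \cite[Chapter 1]{Mat10}. Some care is needed to obtain a bound for every large number of points.

\begin{lemma}\label{lem:lower}
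If $V$ is curved and $r\ge2$, then $\Delta_r(V,m)=\Omega_{V,r}(G(m))$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Write $\Delta(m)=\Delta_r(V,m)$. Adding one point to a set decreases its least discrepancy by at most $1$. It is therefore enough to treat $m=rn$. Let $\mu$ be the measure given by Theorem~\ref{thm:measure} for this $n$, with $W=\Gamma(I)$ and $\eps=1/2$.

The measure $\mu$ has no atoms. By the Vapnik--Chervonenkis uniform law of large numbers, for a sufficiently large $L$ there is a set $P_L\subset W$ of $r^Ln$ distinct points with $e(P_L,\mu)\le1/n$.

Given $P_j$ of size $r^jn$, take one part of a partition of $P_j$ with discrepancy at most $\Delta(r^jn)$. Some halfspace contains all of $P_j$, so the size of this part differs from $r^{j-1}n$ by at most $\Delta(r^jn)$. Adding or removing that many points at most, we obtain $P_{j-1}\subset P_j$ of size $r^{j-1}n$ such that
\[
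\left|\,|P_{j-1}\cap H|-\frac{|P_j\cap H|}r\right|\le2\Delta(r^jn)
\]
for all halfspaces $H$. The final set $P_0$ has $n$ points. Hence
\begin{equation}\label{eq:transfer}
c_1G(n)\le n\,e(P_0,\mu)\le1+2\sum_{j\ge1}r^{1-j}\Delta(r^jn).
\end{equation}

There are two bounds for the terms of this sum. Splitting a set into $r^{j-1}$ blocks of size $rn$ gives $\Delta(r^jn)\le r^{j-1}\Delta(rn)$. Lemma~\ref{lem:upper} and $\alpha<1/2$ give $\Delta(r^jn)\le Cr^{j/2}G(n)$, with $C$ depending only on $V$ and $r$. We use the first bound for $j\le J$ and the second for $j>J$. For a sufficiently large constant $J$, inequality \eqref{eq:transfer} becomes
\[
c_1G(n)\le1+2J\Delta(rn)+\tfrac12c_1G(n).
\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:upper}, only the lower bounds for curved sets remain. Lemma~\ref{lem:lower} with $r=2$ gives the bound on $\disc(V,n)$.

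For tolerance, let $p=\lfloor c_2G(t)\rfloor$, where $c_2>0$ is small in terms of $V$ and $r$. For large $t$, Lemma~\ref{lem:lower} gives a set of $rt+p$ points in $V$ all of whose partitions into $r$ parts have discrepancy at least $p\ge1$. By Lemma~\ref{lem:ls}(2), none of these partitions has tolerance $t$. Adding points to a partition cannot reduce its tolerance, so no subset has such a partition either. Thus $N_V(t,r)>rt+p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
The sphere $S^d$ is curved, and its caps are the traces of halfspaces. Theorem~\ref{thm:main} applies directly.

For balls, lift a finite set $X\subset\R^d$ to the curved set $V=\{(x,\|x\|^2):x\in\R^d\}$. Every ball corresponds to a halfspace. Conversely, the trace of a halfspace on the lifted set is the trace of a ball on $X$, or the complement of such a trace. Since $X$ itself is the trace of a ball, the two discrepancies differ by a factor of at most $2$. Theorem~\ref{thm:main} with $k=d$ finishes the proof.
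\end{proof}

\end{document}
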